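\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[british]{babel}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\IsogPrimeDeg}{\textup{\textsf{IsogPrimeDeg}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{\widehat{vol}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

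\begin{document}

\title[Large quadratic isogeny primes]{Isogenies of large prime degree over varying quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assume the Generalised Riemann Hypothesis. We show that every sufficiently large prime $p$ is the degree of a rational isogeny of a non-CM elliptic curve over at most two quadratic fields. The curves in question are $p$-isogenous to their Galois conjugates, and lie in at most two geometric isogeny classes. The proof combines a Vojta inequality twisted by the Hecke algebra with a transcendence bound for the discriminant of a quadratic point on $X_0(p)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a quadratic field, with non-trivial automorphism $\sigma$. We use the terminology of Banwait \cite{Ban}.

\begin{definition}
A prime $p$ is an \textbf{isogeny prime for $K$} if some elliptic curve over $K$ has a $K$-rational subgroup of order $p$. These primes form the set $\IsogPrimeDeg(K)$.
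\end{definition}

This set contains the twelve isogeny primes for $\Q$ found by Mazur \cite{Maz}, the largest of which is $163$. Complex multiplication makes it infinite for the nine imaginary quadratic fields of class number one, and Momose \cite{Mom} proved that it is finite for all other $K$. Under the Generalised Riemann Hypothesis (GRH), and following work of David and of Larson and Vaintrob \cite{LV}, Banwait made this explicit.

\begin{theorem}[Banwait \cite{Ban}]
Assume GRH. If $K$ is not imaginary of class number one, then a finite superset of $\IsogPrimeDeg(K)$ can be computed from $K$. The fields $\Q(\sqrt{-10})$ and $\Q(\sqrt7)$ have only Mazur's twelve isogeny primes, and $\Q(\sqrt5)$ has these together with $23$ and $47$.
\end{theorem}

Many more fields have since been treated \cite{BD1,BNP}, always with a superset which depends on $K$. One expects that, for curves without complex multiplication (CM), a single bound serves for all quadratic fields. Banwait and Derickx obtained such a bound for some values of the \textbf{signature}. This is the pair $(a,b)$ for which the Galois character $\lambda$ on the kernel satisfies $\lambda^{12}((\alpha))\equiv\alpha^a\sigma(\alpha)^b$ modulo a fixed prime above $p$, for all $\alpha\in K^\times$ prime to $p$.

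\begin{theorem}[Banwait and Derickx, Theorem 1.2 and Appendix in \cite{BD2}]\label{thm:BD}
Assume GRH. If $p$ exceeds an absolute constant, then the signature of a $p$-isogeny over a quadratic field satisfies $a+b=12$.
\end{theorem}

The remaining signatures include those coming from rational points of $X_0^+(p)$. Non-CM points of this kind exist for $p=73$, $103$, $137$, $191$ and $311$ \cite{Gal}. Dogra and Le Fourn \cite{DLF} bounded $\#X_0^+(p)(\Q)$ by a polynomial in $p$. For the other quadratic points of $X_0(p)$, Parent \cite{Par} gave a polynomial height bound under a conjecture of Brumer. For each fixed $p\geq23$, the fields over which $X_0(p)$ acquires a new point have density zero \cite{BT}.

We bound the number of fields independently of $p$, for every signature.

\begin{theorem}\label{thm:main}
Assume GRH. There is an absolute constant $p_0$ such that the following holds for every prime $p>p_0$. Consider all triples $(K,E,C)$ with $K$ a quadratic field, $E/K$ a non-CM elliptic curve, and $C\subset E$ a $K$-rational subgroup of order $p$.
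\begin{enumerate}
\item For each triple, $(E^\sigma,C^\sigma)\cong(E/C,E[p]/C)$ over $\overline\Q$.
\item The curves $E$ lie in at most two $\overline\Q$-isogeny classes, and at most two fields $K$ occur.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Assume GRH. After enlarging $p_0$, any three distinct quadratic fields, none of them imaginary of class number one, satisfy
\[ \IsogPrimeDeg(K_1)\cap\IsogPrimeDeg(K_2)\cap\IsogPrimeDeg(K_3)\subseteq\{p\leq p_0\}. \]
Moreover, there is an absolute constant $B$ such that every prime $p>131$ other than $163$ is an isogeny prime for at most $B$ quadratic fields.
\end{corollary}

The proof sets two height bounds against each other. The first says that three pairwise non-isogenous rational points of $X_0^+(p)$ cannot all have $j$-height above $p^{1/2+\epsilon}$. It exploits the quotient of $J_0(p)$ of analytic rank one, as in \cite{DLF}. On the Hecke components of this quotient any two rational points are proportional, which is the situation of the Dem'janenko--Manin method. We combine this with the inequalities of Mumford \cite{Mum} and Vojta \cite{Voj}, following Parent in working with Arakelov theory on $X_0(p)^2$. The second bound says that every non-CM quadratic point has $j$-height above $p^{1/2+\eta}$, for a fixed $\eta>0$. For this we show by an auxiliary polynomial that the logarithm of the conductor is much smaller than the height, and then apply the Chebotarev density theorem.

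GRH is needed only for Dedekind zeta functions, and only in Proposition~\ref{prop:GRH}. A proof of GRH is mentioned in \cite[\S1.3]{Yap}; we do not rely on it, and keep the hypothesis. We have not computed $p_0$.

Sections~\ref{sec:heights} and~\ref{sec:corr} collect estimates for heights and for correspondences on $X_0(p)$. Section~\ref{sec:vojta} proves the Vojta inequality, and Section~\ref{sec:three} deduces the first bound. Sections~\ref{sec:disc} and~\ref{sec:GRH} give the ingredients of the second, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:end}.

\medskip
\emph{A question.} The expected number of fields in Theorem~\ref{thm:main} is zero. Our argument compares points with one another, and so cannot exclude a solitary point of large height. Can a Heegner point be made to serve as its partner?

\section{Recap on heights}\label{sec:heights}

Throughout, $p$ is a large prime. We write $A\lesssim B$ if $A\leq C_\epsilon p^\epsilon B$ for every $\epsilon>0$, and $A=\tO(B)$ if $|A|\lesssim B$. The symbol $o(\cdot)$ refers to $p\to\infty$. We fix $0<\eta\leq1/100$, to be chosen in Section~\ref{sec:disc}.

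Let $X=X_0(p)$, with genus $g\sim p/12$, Jacobian $J$ and Atkin--Lehner involution $w$. The real Hecke algebra $\T$ is isomorphic to $\R^g$ via $e\mapsto(e_f)$, where $f$ runs over the newforms of weight $2$ and level $p$. Put
\[ \tr e=\sum_fe_f,\qquad (e,e')=\frac{\tr(ee')}{g},\qquad \|e\|^2=(e,e),\qquad\|e\|_\infty=\max_f|e_f|. \]

\begin{theorem}[Gross--Zagier \cite{GZ}, Kolyvagin--Logachev \cite{KL}, Kowalski--Michel \cite{KM}]\label{thm:rank}
If $L(f,s)$ vanishes to order $r\leq1$ at $s=1$, then $w_f=(-1)^{r+1}$, and the $f$-eigenspace of $J(\Q)\otimes\R$ has dimension $r$. For large $p$, at least $g/3$ newforms have $r=1$.
\end{theorem}

Let $\xi$ be the canonical class divided by $2g-2$. We identify $x\in X(\overline\Q)$ with the vector $x-\xi$ of $J(\overline\Q)\otimes\R$. The N\'eron--Tate pairing $\ip{\ }{\ }$ is normalised as the negative of the arithmetic intersection pairing. We write $h(x)=|x|^2=\ip xx$, and $x=\sum_fx_f$ for the orthogonal decomposition under $\T$. The Weil height of $j(x)$ is denoted $h_j(x)$.

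We use Zhang's admissible metrics \cite{Zh1,Zh2}, with measures $\mu_v$ and Green functions $G_v$ satisfying $\int G_v(x,\cdot)\,d\mu_v=0$. Sums over places are averaged over Galois conjugates. Let $F$ be the admissible dualising sheaf divided by $2g-2$. It is nef, and for $x\neq y$ one has
\begin{equation}\label{eq:adm}
h_F(x)=\frac{h(x)+F^2}{2g},\qquad \sum_vG_v(x,y)=h_F(x)+h_F(y)-F^2-\ip xy .
\end{equation}
For an integrable adelic line bundle $M$ of degree zero and class $[M]$, the Hodge index theorem gives
\begin{equation}\label{eq:hodge}
\begin{aligned}
h_M(x)&=M\cdot F-\ip{[M]}x-\sum_v\int G_v(x,\cdot)\,c_1(M)_v,\\
-M^2&=|[M]|^2+\sum_v\iint G_v\,c_1(M)_v\,c_1(M)_v .
\end{aligned}
\end{equation}
Michel and Ullmo \cite{MU} proved that the dualising sheaf has self-intersection $\sim3g\log p$, and that $(2g-2)(\xi-\infty)$ has height $\lesssim1$. Hence
\begin{equation}\label{eq:MU}
0<F^2\lesssim1/p,\qquad|\xi-\infty|\lesssim1/p .
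\end{equation}

Let $\nu_0$ be the measure on $X(\C)$ which equals $|dq|^2$ on the cusp disc $\{\operatorname{Im}\tau>2\}$ and on its image under $w$, and equals hyperbolic area on their complement $X^0$. Every point is the centre of a chart $z$ onto the unit disc on which $|dz|^2\ll\nu_0$. Indeed, near a cusp or an elliptic point one takes a Euclidean disc in the standard parameter, and elsewhere a hyperbolic disc of fixed radius. The Bergman kernel increases on passing to an open subset, so $g\mu_\infty\ll|dz|^2$ for $|z|\leq3/4$. In particular $\mu_\infty\ll\nu_0/p$.

At $p$, the reduction graph consists of two vertices joined by $g+1$ edges of lengths between $1$ and $3$. A chart at $x$ then means a parameter on its residue disc, in the minimal regular model over a field of definition of $x$. Call a probability measure at $v$ \textbf{diffuse} if $v=\infty$ and it is $\ll\nu_0/p$, or if $v=p$ and it is supported on the two vertices.

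\begin{lemma}\label{lem:green}
Let $v\in\{p,\infty\}$, let $\nu$ be diffuse, and let $z$ be a chart at $x$. Then
\[ -G_v(x,y)\lesssim1/p,\qquad\int G_v(x,\cdot)\,d\nu=\tO(1/p),\qquad\log\|dz\|_v(x)\lesssim1 . \]
\end{lemma}

\begin{proof}
Let $v=\infty$. Write $K_t$ for the hyperbolic heat kernel and $A\asymp p$ for the area, and put $G^*=2\pi\int_0^\infty(K_t-1/A)\,dt$. Comparison with level one gives $K_1(x,x)\ll p$ on $X^0$. By Selberg's spectral gap, $|K_t-1/A|\ll p\exp(-3t/16)$ on $X^0\times X^0$ for $t\geq1$. We also have $K_t\geq0$ and $\int K_t(x,\cdot)\,d\nu\ll1/p$ for all $t$. Cutting the integral at a large multiple of $\log p$, we find that
\[ -G^*\lesssim1/p,\qquad U_\nu(x):=\int G^*(x,\cdot)\,d\nu=\tO(1/p) \]
on $X^0$. The spectral gap also gives $\int U_\nu\,d\nu'=O(1/p)$ for diffuse $\nu'$. With $\mu=\mu_\infty$ we have
\begin{equation}\label{eq:change}
G_\infty(x,y)=G^*(x,y)-U_\mu(x)-U_\mu(y)+\int U_\mu\,d\mu ,
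\end{equation}
which proves the first two assertions on $X^0$. They extend to the cusp discs by the maximum principle, since $\mu$ and $\nu$ have potentials of size $O(1/p)$ there. Together they give $\int|G_\infty(x,\cdot)|\,d\nu_0\lesssim1$. The third assertion follows, because $\log\|dz\|(x)$ is the value at $z=0$ of the subharmonic function $G_\infty(x,\cdot)+\log|z|$.

Let $v=p$. Then $G_p/\log p$ is a non-negative intersection number plus the Green function of the graph. The latter is given by the right side of \eqref{eq:change}, where now $\mu=\mu_p$ and $G^*$ is the Green function grounded at one of the two vertices. We have $0\leq G^*\leq3$. For points on different edges, $G^*$ is at most the resistance between the vertices, which is $O(1/g)$. Each closed edge has $\mu$-mass at most $1/g$, so $U_\mu=O(1/g)$. Thus the Green function of the graph is $G^*+O(1/g)$, and all three assertions follow.
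\end{proof}

For $e\in\T$, let $\Theta_e$ be the adelic $\R$-line bundle with height $\ip x{ex}$, pulled back from a canonically metrised bundle on $J$. It has degree $2\tr e$, it is nef if $e\geq0$, and $\Theta_1=2gF-F^2$. Let $c_e$ be the class of $(\tr e/g)\Theta_1-\Theta_e$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item \textup{(Mumford's inequality)} If $x\neq y$, then
\[ \ip xy\leq\frac{h(x)+h(y)}{2g}+\tO(1/p). \]
\item If $x$ is not a cusp, then $h(x)=\frac{2g}{p+1}h_j(x)+\tO(\sqrt{h(x)}+1)$. In particular, if $x$ and $y$ are linked by an isogeny of degree $p^{O(1)}$, then $h(y)=h(x)+\tO(\sqrt{h(x)}+1)$.
\item For $e\in\T$ we have $\ip x{ex}=\frac{\tr e}gh(x)+\ip{c_e}x+\tO(\|e\|_\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:adm} and Lemma~\ref{lem:green}, as $G_v\geq0$ at the good places.

For (2), let $L=j^*\mathcal O(1)/(p+1)$ with the Fubini--Study metric. Its curvature is diffuse at $p$ and $\infty$, and $L^2=O(1/p)$. The bundle $M=L-F$ has class $\infty-\xi$. By \eqref{eq:hodge} and \eqref{eq:MU}, both $M^2$ and $2M\cdot F=L^2-F^2-M^2$ are $\tO(1/p)$. Hence $h_M(x)=\tO((\sqrt{h(x)}+1)/p)$, as required. An isogeny of degree $N$ changes $h_j$ by $O(1+\log N)$ \cite{Paz}.

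For (3), apply \eqref{eq:hodge} to $M=\Theta_e-(\tr e/g)\Theta_1$. Since $\|e\|_\infty\Theta_1\pm\Theta_e$ is nef, we have $|M\cdot F|\lesssim\|e\|_\infty$ and $|c_1(M)_v|\leq4g\|e\|_\infty\mu_v$. Finally, $\int|G_v(x,\cdot)|\,d\mu_v\lesssim1/p$ by Lemma~\ref{lem:green}.
\end{proof}

\section{Correspondences of small degree}\label{sec:corr}

For $p\nmid n$, let $\Gamma_n$ be the correspondence of cyclic $n$-isogenies, so that $T_n=\sum_{k^2\mid n}\Gamma_{n/k^2}$. We call $\Gamma_n$ and $w\Gamma_n$ \textbf{modular}, and write $\delta_\Gamma$ for the degree of $\Gamma$. Let $\cH$ be the set of modular correspondences of degree less than $p/1000$. Since $\Gamma$ preserves the cusps, \eqref{eq:MU} relates its action on vectors to its action on divisors:
\begin{equation}\label{eq:vec}
\Gamma x=\sum_{z\in\Gamma(x)}z+\tO(\delta_\Gamma/p).
\end{equation}
For $n\leq p^{O(1)}$, the Eichler--Selberg trace formula (see \cite{Bru}) gives
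\begin{equation}\label{eq:trace}
\tr\Gamma_n=\tO(n)\quad(n>1),\qquad\tr w\Gamma_n=\tO(n+\sqrt{pn}).
\end{equation}

By Ribet \cite{Rib}, every geometric endomorphism of $J$ lies in $\T$. The next lemma recognises modular correspondences by a commutation property, in the spirit of Clozel and Ullmo \cite{CU}.

\begin{lemma}\label{lem:class}
Let $\Gamma\subset X\times X$ be an irreducible complex curve, with degrees $\delta_1,\delta_2\geq1$ over the factors, acting on $J$ as $\gamma\in\T$. Then either $\Gamma\in\cH$, or $\tr\gamma^2\ll\delta_1\delta_2$.
\end{lemma}

\begin{proof}
We have $\Gamma^2=2\delta_1\delta_2-2\tr\gamma^2$. Adjunction and Riemann--Hurwitz give
\[ \Gamma^2+(2g-2)(\delta_1+\delta_2)\geq(2g-2)\max\delta_i , \]
so $\tr\gamma^2\leq\delta_1\delta_2+g\min\delta_i$. We may therefore assume that $\max\delta_i<p/1000$.

As $\T$ is commutative, $\Gamma T_2(a)+T_2\Gamma(b)$ is linearly equivalent to $T_2\Gamma(a)+\Gamma T_2(b)$ for all points $a,b$. These divisors have degree below $6p/1000$, while the gonality of $X$ is at least $7p/800$ \cite{Abr}. So they are equal, and varying $a$ shows that $\Gamma T_2=T_2\Gamma$ as correspondences.

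The support of $\Gamma(\infty)$ is then finite and $T_2$-stable, so it consists of cusps. Replacing $\Gamma$ by $w\Gamma$ if necessary, we may assume that $(\infty,\infty)\in\Gamma$. Write the branches there as
\[ \phi(q)=cq^r(1+c'q^k+\cdots),\qquad c'\neq0, \]
with $k=\infty$ for a monomial. As $\phi$ varies, the series $\phi(q^2)$ and $\phi(\pm q^{1/2})$ form the same set as the series $\phi^2$ and $\pm\phi^{1/2}$. If some $k$ were finite, half of the least one would occur in the first set but not in the second. So all branches are monomials. Their coefficients form a finite set which, modulo roots of unity, is stable under squaring, so they are roots of unity.

Hence $\Gamma$ is the image of a map $\tau\mapsto r\tau+r'$ with $r,r'\in\Q$, and comes from a double coset in $\mathrm{GL}_2^+(\Q)$. Its degree is prime to $p$, so this coset normalises the Iwahori subgroup at $p$. Thus $\Gamma\in\cH$.
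\end{proof}

\begin{definition}
An element $e\in\T$, depending on $p$, is \textbf{tame} if $\|e\|\lesssim1$ and $F\cdot\Theta_{e^2}\lesssim1$. For a formal sum $W=\sum_{\Gamma\in\cH}a_\Gamma\Gamma$ with real coefficients, put
\[ \ell(W)=\sum|a_\Gamma|\delta_\Gamma,\qquad Q(W)=\sum a_\Gamma^2\delta_\Gamma . \]
\end{definition}

The element $1$ is tame, and so is a sum of two tame elements. If $e$ is tame and $|e'_f|\lesssim|e_f|$ for all $f$, then $e'$ is tame. Our estimates for tame elements are uniform once the implied constants in the definition are fixed.

\begin{lemma}\label{lem:short}
Write $\ell=\ell(W)$ and $Q=Q(W)$.
\begin{enumerate}
\item We have $\tr W^2=gQ+\tO(\ell^2+\ell\sqrt{pQ})$.
\item If all $a_\Gamma\geq0$, and $x$ is a non-cuspidal non-CM point with $h=h(x)$, then
\[ |Wx|^2\leq Qh+\tO\big(Q(\sqrt h+1)+\ell^2(h+1)/p\big). \]
\item If $\ell\lesssim\sqrt p$ and $Q\lesssim1$, then $W$ is tame and $|c_W|^2\lesssim\sqrt p$.
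\item If $w\Gamma_n\in\cH$, then $|c_{w\Gamma_n}|^2\lesssim\sqrt{pn}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Splitting the sum at degree $\ell/\sqrt Q$ and using Cauchy--Schwarz gives
\begin{equation}\label{eq:half}
\Big(\sum|a_\Gamma|\sqrt{\delta_\Gamma}\Big)^2\ll\ell\sqrt Q .
\end{equation}
The identity occurs in $\Gamma\Gamma'$ with multiplicity $\delta_\Gamma$ if $\Gamma=\Gamma'$, and not otherwise. By the Hecke relations and \eqref{eq:trace}, the other terms have total trace $\tO(\delta_\Gamma\delta_{\Gamma'}+\sqrt{p\delta_\Gamma\delta_{\Gamma'}})$. This proves (1). For (2), the points of the divisors $\Gamma(x)$ are all distinct, so we may apply \eqref{eq:vec} and Lemma~\ref{lem:basic}(1),(2).

In (3) we may assume that all $a_\Gamma\geq0$. By (1), $\|W\|\lesssim1$, so the nef bundle $L=\Theta_{W^2}+gF$ has degree $\lesssim g$. By (2), the infinitely many points with $j=2^{-1/k}$, $k\geq1$, have $h_L\lesssim1$. Zhang's theorem on successive minima \cite{Zh2} then gives $2gF\cdot\Theta_{W^2}\leq L^2\lesssim g$. Thus $W$ is tame.

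It remains to bound the classes $c_W$. We have $c_1=0$. For $\Gamma\neq1$, restricting $\mathcal O(\Gamma)$ to the diagonal shows that $c_\Gamma$ is the sum of the fixed points of $\Gamma$, up to an error $\tO(\delta_\Gamma/p)$. The cusps among these fixed points are negligible by \eqref{eq:MU}.

The remaining fixed points have CM. A point of discriminant $-D$ occurs with multiplicity $O(r_D(n))$ in the case of $\Gamma_n$, and $O(r'_D(n))$ in the case of $w\Gamma_n$, where
\[ r_D(n)=\#\{(t,k):k\geq1,\ t^2+Dk^2=4n\},\qquad r'_D(n)=\#\{k\geq1:Dk^2=4pn\}. \]
In the second case we have used that the trace of the endomorphism is divisible by $p$, hence zero. At most two of these points lie over each $j$-invariant. By Lemma~\ref{lem:basic}(2) and the usual estimate for $j$ at reduced forms, the points of discriminant $-D$ therefore satisfy $\sum(1+h(z))\lesssim\sqrt D$.

We may treat the two cases, and each range $N\leq n<2N$, separately. Write $a_n$ for the coefficients. In the first case, Mumford's inequality gives
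\[ |c_W|^2\lesssim\sum_D\sqrt D\Big(\sum_na_nr_D(n)\Big)^2+\frac1p\Big(\sum_na_nn\Big)^2 . \]
We have $\sum_nr_D(n)\ll N/\sqrt D$ and $\sum_Dr_D(n)\lesssim\sqrt N$. By Cauchy--Schwarz, the right side is $\lesssim\sqrt NQ+\ell^2/p$. In the second case $\sum_nr'_D(n)\ll\sqrt{pN/D}$ and $\sum_Dr'_D(n)\lesssim1$, and the same argument gives
\[ |c_W|^2\lesssim\sqrt{pN}\sum_na_n^2+\Big(\sum_na_n\sqrt n\Big)^2 . \]
Since $N<p$, these bounds and \eqref{eq:half} prove (3) and (4).
\end{proof}

\section{A Vojta inequality with Hecke coefficients}\label{sec:vojta}

The main result of this section is as follows.

\begin{proposition}\label{prop:vojta}
Let $x,y\in X(\overline\Q)$ have heights $h\geq h'\geq p^{1/2+6\eta}$, and put
\[ d=p^{1/2+\eta},\qquad d_1=d\sqrt{h'/h},\qquad d_2=d\sqrt{h/h'} . \]
Let $e$ be tame, with $\tr(e\Gamma)\leq d_2\delta_\Gamma/5$ for all $\Gamma\in\cH$. Suppose that either
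\begin{enumerate}
\item[(a)] $-e$ satisfies the same inequalities, or
\item[(b)] $\|e\|_\infty\lesssim1$ and $h'\geq p^{1+3\eta}$.
\end{enumerate}
Then $\ip x{ey}\lesssim p^{-\eta}\sqrt{hh'}$.
\end{proposition}

After a small perturbation we may take $e$, $d_1$ and $d_2$ to be rational. On $X\times X$, let $F_i$ be the pull-backs of $F$. Let $P$ be the pull-back of the canonically metrised Poincar\'e bundle whose height is $\ip x{ey}$. It is flat on the fibres of both projections, and its Deligne pairing with itself along either projection is $-\Theta_{e^2}$. The arithmetic intersection numbers are therefore
\begin{equation}\label{eq:int}
F_i^3=0,\quad F_1^2F_2=F_1F_2^2=F^2,\quad PF_iF_j=0,\quad P^2F_i=-F\cdot\Theta_{e^2}.
\end{equation}
A positive semidefinite form on $J\times J$ gives a nef bundle, so for positive $\alpha_i$,
\begin{equation}\label{eq:nef}
\alpha_1F_1+\alpha_2F_2\pm P\ \text{ is nef whenever }\ \alpha_1\alpha_2\geq g^2\|e\|_\infty^2 .
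\end{equation}
Put $V=d_1F_1+d_2F_2-P$. A subscript $\Q$ indicates an intersection number on the generic fibre, and $V+C$ denotes $V$ with its heights raised by the constant $C$.

The metric on $V$ need not be semipositive. Vojta meets this difficulty with analytic torsion; we use the following substitute.

\begin{lemma}\label{lem:vol}
If $V$ is ample on the generic fibre, then $\vol(V+C)\geq V^3+3CV_\Q^2$ for all large $C$.
\end{lemma}

\begin{proof}
We use two theorems of Yuan \cite{Yu1,Yu2}, which extend to adelic metrics by uniform approximation. The first is that $\vol(A-B)\geq A^3-3A^2B$ for nef $A$ and $B$. The second, proved also by H.~Chen, is that a big bundle $L$ can be written on a birational modification as $A+N$, with $A$ nef, $N$ effective, and $A^3$ arbitrarily close to $\vol(L)$.

By \eqref{eq:nef}, there is $\alpha>0$ such that $V+\alpha F_1$ is nef. Take $C\geq\alpha F^2$ so large that $V+C$ is big, and put $L_t=V+C+tF_1$ for $0\leq t\leq\alpha$. Write $L_t=A+N$ as above. The projection formula gives $NF_1^2=F^2(NF_1)_\Q$, and so
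\[ NL_tF_1=N(V+\alpha F_1)F_1+\big(C-(\alpha-t)F^2\big)(NF_1)_\Q\geq0 . \]
Also $NAF_1\geq0$, whence $A^2F_1\leq L_t^2F_1$. Applying the first theorem to $A-sF_1$ yields
\[ \vol(L_{t-s})\geq\vol(L_t)-3sL_t^2F_1 . \]
Now $\vol(L_\alpha)=L_\alpha^3$, since $L_\alpha$ is nef, and $3L_t^2F_1$ is the derivative of $L_t^3$. Passing from $t=\alpha$ to $t=0$ in steps of size $s\to0$ gives $\vol(L_0)\geq L_0^3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vojta}]
\emph{Step 1: ampleness.} We claim that $V_0=\frac12(d_1F_1+d_2F_2)-P$ is ample on the generic fibre. Its square is $d^2/2-2\tr e^2>0$, and it is positive on fibres. On a curve as in Lemma~\ref{lem:class} its degree is
\[ \tfrac12(d_1\delta_1+d_2\delta_2)-2\tr(e\gamma). \]
For $\Gamma\in\cH$ this is positive by hypothesis. For the other curves it is at least $(d-\tO(\sqrt p))\sqrt{\delta_1\delta_2}>0$, by Cauchy--Schwarz. The Nakai--Moishezon criterion proves the claim.

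\emph{Step 2: a first upper bound for the volume.} Put $\kappa=VF_1F_2=(d_1+d_2)F^2$. Intersecting the divisor of a section with the nef bundles $F_1$ and $F_2$ shows that every line in $H^0(m(V+C))$ has arithmetic degree at most $m(C+\kappa)$. By Minkowski's second theorem,
\begin{equation}\label{eq:up}
\vol(V+C)\leq3(C+\kappa)V_\Q^2 .
\end{equation}
By \eqref{eq:MU}, \eqref{eq:int} and tameness,
\begin{equation}\label{eq:def}
3\kappa V_\Q^2-V^3=P^3+\tO(d_2p^{2\eta}).
\end{equation}
Lemma~\ref{lem:vol} and \eqref{eq:up} show that the left side is non-negative. Hence
\begin{equation}\label{eq:oneside}
-P^3\lesssim d_2p^{2\eta}.
\end{equation}

\emph{Step 3: the effect of the point $(x,y)$.} Write $B=\ip x{ey}=b\sqrt{hh'}$. We may assume that $b\geq p^{-\eta}$, and we have $b\leq\|e\|_\infty\lesssim\sqrt p$. Put $a=b/10$ and $a_i=ad_i/d$, so that $a_i\leq d_i/2$. Work over a field of definition of $x$ and $y$.

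Consider the Taylor coefficients at $(x,y)$ of a section of $mV$, of orders $(i_1,i_2)$ with $i_1<ma_1$ and $i_2<ma_2$. There are $\sim a^2m^2$ of them. By Step~1, $V$ remains ample after subtracting $a_1F_1$, $a_2F_2$ or both. By the Koszul complex and Serre vanishing, the coefficients are therefore independent linear forms on $H^0(mV)$ for large $m$.

Filter $H^0(mV)$ by the successive vanishing of these coefficients, in order of increasing $i_1+i_2$. Each graded piece is mapped isomorphically to the fibre at $(x,y)$ of $mV+i_1\omega_1+i_2\omega_2$, where $\omega_i=(2g-2)F_i$. We bound the norm of this map at each place.

At a finite place, the metric of $V$ is a constant multiple of a model metric on the product of the two residue discs. So the Taylor coefficients are bounded by the supremum norm. At an infinite place, use the polydisc $|z_1|,|z_2|\leq1/2$. There $\mu_\infty$ has a potential of size $O(1/g)$. Moreover $P$ has a potential of size $O(\|e\|_\infty)$, given by a Hermitian form in the primitives of an orthonormal basis of differentials. Cauchy's inequality applies. With the bound for $\|dz\|$ in Lemma~\ref{lem:green}, the logarithms of the norms add up to
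\[ \lesssim m(d_2/p+\sqrt p)+i_1+i_2 , \]
which is $o(mB)$. By \eqref{eq:adm}, the degree of the target is at most
\[ m\big(-B+O(d\sqrt{hh'}/g)\big)+i_1(h+1)+i_2(h'+1)\leq-\big(\tfrac45+o(1)\big)mB . \]

So in $H^0(m(V+C))$ each of these $\sim a^2m^2$ graded pieces has degree at most $m(C-B/2)$, which we may assume to be positive. On the last step of the filtration we keep the bound $m(C+\kappa)$. The logarithm of the number of small sections is, up to $o(m^3)$, the largest arithmetic degree of a subspace \cite{GS}. Therefore \eqref{eq:up} improves to
\[ \vol(V+C)\leq3(C+\kappa)V_\Q^2-3a^2B . \]
By Lemma~\ref{lem:vol} and \eqref{eq:def},
\begin{equation}\label{eq:gain}
\tfrac3{100}b^3\sqrt{hh'}\leq P^3+\tO(d_2p^{2\eta}).
\end{equation}

\emph{Step 4: bounding $P^3$.} In case (a), we apply \eqref{eq:oneside} to $-e$ and obtain $P^3\lesssim d_2p^{2\eta}$. Then \eqref{eq:gain} gives $b^3\lesssim dp^{2\eta}/h'\leq p^{-3\eta}$.

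In case (b), put $G=g\|e\|_\infty(F_1+F_2)$, $A=G+P$ and $s=-P^2G$. Then $0\leq s\lesssim p$, and $A$ is nef by \eqref{eq:nef}. In particular $G^3-s=A^2G\geq0$. The arithmetic Hodge index theorem \cite{YZ} gives $(A^2G)^2\geq A^3\cdot AG^2$, that is,
\[ (G^3-s)^2\geq(G^3-3s+P^3)\,G^3 . \]
Hence $P^3\leq2s\lesssim p$, and \eqref{eq:gain} gives $b^3\lesssim p^{-3\eta}+p/h'\leq2p^{-3\eta}$.
\end{proof}

\section{Three is a crowd}\label{sec:three}

We first reduce arbitrary tame elements to case (a) of Proposition~\ref{prop:vojta}.

\begin{lemma}\label{lem:dec}
Let $e$ be tame and $d_2\geq p^{1/2+\eta}$. Then $e=e_0+W_+-W_-$, where the three terms are tame and $W_\pm$ are non-negative combinations of elements of $\cH$, such that
\begin{enumerate}
\item $|\tr(e_0\Gamma)|\leq d_2\delta_\Gamma/5$ for all $\Gamma\in\cH$;
\item $\ell(W_\pm)\lesssim p/d_2$ and $Q(W_\pm)=\|W_\pm\|^2+\tO(p^{-\eta})$;
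\item $\|e_0\|^2\leq(e,e_0)$, $(e_0,W_+)\geq0$ and $(W_+,W_-)=\tO(p^{-\eta})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_0$ be the point nearest to $e$ in the polyhedron defined by (1). Then $W=e-e_0$ lies in the normal cone at $e_0$. So $W=\sum a_\Gamma\Gamma$, with $a_\Gamma\tr(e_0\Gamma)=|a_\Gamma|d_2\delta_\Gamma/5$ for each $\Gamma$. Let $W_\pm$ be the positive and negative parts of this sum. The first two claims of (3) follow, and
\[ \tr e^2=\tr e_0^2+\tfrac25d_2\,\ell(W)+\tr W^2 . \]
Thus $\ell(W)\lesssim p/d_2\leq p^{1/2-\eta}$ and $\|W\|\lesssim1$. Lemma~\ref{lem:short}(1) now gives $Q(W)\lesssim1$. Applied to $W$ and $W_\pm$, it also gives the rest of (2) and (3). Tameness follows from Lemma~\ref{lem:short}(3).
\end{proof}

The height of a large point is shared evenly among the newforms.

\begin{proposition}\label{prop:equi}
If $h=h(x)\geq p^{1/2+6\eta}$ and $e$ is tame, then
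\[ \sum_f|e_f|\cdot\big||x_f|^2-h/g\big|\lesssim p^{-\eta}h . \]
\end{proposition}

\begin{proof}
We may change the signs of the $e_f$, so it suffices to bound $\ip x{ex}-h\tr e/g$. Decompose $e$ by Lemma~\ref{lem:dec} with $d_2=p^{1/2+\eta}$. For $e_0$, apply Proposition~\ref{prop:vojta}(a) with $y=x$, and note that $|\tr e_0|\leq d_2$. By Lemmas~\ref{lem:basic}(3) and~\ref{lem:short}(3), the terms $W_\pm$ contribute $\tO(p^{1/4}\sqrt h+\sqrt p)$.
\end{proof}

For points $x$ and $y$, define $b(x,y)\in\T$ by letting its $f$-coordinate be the cosine of the angle between $x_f$ and $y_f$. We take this to be $0$ if either vector vanishes. Since $|\sqrt{uv}-1|\leq|u-1|+|v-1|$, Proposition~\ref{prop:equi} shows that
\begin{equation}\label{eq:cos}
\ip x{ey}=\big((e,b(x,y))+\tO(p^{-\eta})\big)\sqrt{h(x)h(y)}
\end{equation}
whenever $e$ is tame and both heights are at least $p^{1/2+6\eta}$.

Call a point \textbf{large} if it is non-cuspidal, non-CM, and has height at least $p^{1/2+6\eta}$.

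\begin{lemma}\label{lem:pair}
Let $x,y$ be non-isogenous large points with heights $h\geq h'$, and put $b=b(x,y)$. There is a non-negative combination $W$ of elements of $\cH$ such that
\[ \ell(W)\lesssim p^{1/2-\eta}\sqrt{h'/h},\qquad|(W+b)z|=o(|z|)\ \text{ for every large point }z . \]
\end{lemma}

\begin{proof}
Write $b=e_0+W_+-W_-$ by Lemma~\ref{lem:dec}, with $d_2$ as in Proposition~\ref{prop:vojta}. That proposition and \eqref{eq:cos} give $\|e_0\|^2\leq(b,e_0)\lesssim p^{-\eta}$.

The point $x$ does not occur in the divisor $W_+(y)$. So Mumford's inequality gives
\[ \ip x{W_+y}\lesssim\ell(W_+)h/p\lesssim p^{-1/2}\sqrt{hh'} . \]
By \eqref{eq:cos} again,
\[ \|W_+\|^2=(b,W_+)-(e_0,W_+)+(W_+,W_-)\lesssim p^{-\eta}. \]
Thus $W=W_-$ satisfies $\|W+b\|=o(1)$.

For a large point $z$, Lemma~\ref{lem:short}(2) gives $|Wz|^2\leq(\|W\|^2+o(1))h(z)$. Applying Proposition~\ref{prop:equi} to the tame element $2Wb+b^2$, we conclude that
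\[ |(W+b)z|^2\leq\big(\|W\|^2+2(W,b)+\|b\|^2+o(1)\big)h(z)=o(h(z)).\qedhere \]
\end{proof}

The final step uses the sign of a triple product. A similar device, the trace of the cube of a matrix, is familiar in the study of almost-equidistant sets; see \cite{Pol}.

\begin{proposition}\label{prop:three}
For large $p$, there are no three pairwise non-isogenous large points of $X$ which map to $X_0^+(p)(\Q)$.
\end{proposition}

\begin{proof}
Let $x_1,x_2,x_3$ be such points, with heights $h_1\geq h_2\geq h_3$. Put $b=b(x_1,x_2)$, $b'=b(x_2,x_3)$ and $b''=b(x_1,x_3)$. Let $W$ and $W'$ be attached to $b$ and $b'$ by Lemma~\ref{lem:pair}. The divisors $W(x_1)$ and $W'(x_3)$ are disjoint, so Mumford's inequality gives
\[ \ip{Wx_1}{W'x_3}\lesssim\ell(W)\ell(W')h_1/p\lesssim p^{-2\eta}\sqrt{h_1h_3}. \]
On the other hand, Lemma~\ref{lem:pair} and \eqref{eq:cos} give
\[ \ip{Wx_1}{W'x_3}=\ip{bx_1}{b'x_3}+o(\sqrt{h_1h_3})=\Big(\frac1g\sum_fb_fb'_fb''_f+o(1)\Big)\sqrt{h_1h_3}. \]
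Hence $\sum_fb_fb'_fb''_f\leq o(g)$.

Suppose that $f$ has analytic rank one. The vectors $x_i+wx_i$ are rational, so by Theorem~\ref{thm:rank} the three vectors $(x_i)_f$ lie on a line. By Proposition~\ref{prop:equi} they are non-zero for all but $o(g)$ forms, and then $b_fb'_fb''_f=1$. For every other $f$, the Gram determinant
\[ 1+2b_fb'_fb''_f-b_f^2-(b'_f)^2-(b''_f)^2 \]
is non-negative, which forces $b_fb'_fb''_f\geq-1/8$. The sum is therefore at least $g/3-g/12-o(g)$, a contradiction.
\end{proof}

\section{Bounding the discriminant}\label{sec:disc}

In the rest of the paper, $x=(E,C)$ is a non-cuspidal non-CM point of $X(K)$, where $K$ is quadratic of discriminant $\Delta_K$. By Mazur's theorem, $x\neq x^\sigma$. Let $M$ be the product of the rational primes lying below a prime of $K$ at which no quadratic twist of $E$ has good reduction. Put
\[ \cN=\log(p\,|\Delta_K|\,M). \]

\begin{proposition}\label{prop:disc}
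If $\eta$ is a sufficiently small absolute constant, then
\[ \cN\lesssim p^{-10\eta}h(x)+p^{1/4}. \]
\end{proposition}

The factor $M$ is easily dealt with. At a prime not dividing $6p$ which contributes to $M$, the point $x$ meets a cusp or an elliptic point. There are at most six such points, each of height $\lesssim1$. So \eqref{eq:adm}, Lemma~\ref{lem:green} and Cauchy--Schwarz give
\begin{equation}\label{eq:M}
\log M\lesssim h(x)/p+\sqrt{h(x)}+1 .
\end{equation}
To bound $\Delta_K$ we use that $x$ and $x^\sigma$ meet at every ramified prime, and that the modular curves of all levels are solutions of one differential equation.

\subsection*{The differential equation}
Let $\Lambda$ be Legendre's modular function, and let $Y$ be the open modular curve for $\Gamma(2)\cap\Gamma_0(p)$. Over $\Z[1/2p]$, both $\Lambda(\tau)$ and $\Lambda(p\tau)$ are \'etale maps from $Y$ to $\mathbb P^1\setminus\{0,1,\infty\}$.

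Fix a lift $\tilde x\in Y$ of $x$. For each prime $q\mid\Delta_K$ with $q\nmid2pM$, one of the six lifts of $x^\sigma$ is congruent to $\tilde x$ modulo some prime above $q$. Choose a lift $\tilde y$, let $\mathcal B$ be the set of primes $q$ for which it has this property, and put $\beta=\sum_{q\in\mathcal B}\log q$. It suffices to bound $\beta$. All these points are defined over a field of bounded degree.

Let $(a,b)$ and $(a^*,b^*)$ be the values of $(\Lambda(\tau),\Lambda(p\tau))$ at $\tilde x$ and $\tilde y$. Put $s=a^*-a$. We may assume that $\mathcal B\neq\emptyset$, and then $s\neq0$ by \'etaleness. Near $\tilde x$, write $\Lambda(p\tau)=\phi(\Lambda(\tau))$. Put
\[ b_1=\phi'(a),\qquad b_2=\phi''(a),\qquad u=\big(a(1-a)b(1-b)b_1\big)^{-1}, \]
and let $\mathbf x=(s,a,b,b_1,b_2,b^*,u)\in\mathbb A^7$. We use the same letters for the coordinate functions on $\mathbb A^7$.

The height $H$ of $\mathbf x$ satisfies
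\begin{equation}\label{eq:H}
H\ll h_j(x)+\log p .
\end{equation}
To see this, take a short Weierstrass model of $E$ of height $O(h_j(x)+1)$. The first three power sums of the abscissae of $C$ have height $O(h_j(x)+\log p)$, by the usual bounds for torsion points at each place. V\'elu's formulae express $E_4(p\tau)$, $E_6(p\tau)$ and $pE_2(p\tau)-E_2(\tau)$ in terms of these sums and $p$. Ramanujan's differential equations then give $b_1$ and $b_2$ by algebraic expressions of bounded complexity.

Write $\tau(\cdot)$ for a local inverse of $\Lambda$. The germs $\Lambda\circ\gamma\circ\tau$ with $\gamma\in\mathrm{PGL}_2(\C)$ are the solutions of a third order Schwarzian equation over $\Q$, and $\phi$ is one of them. Hence $\phi^{(i)}(a)/i!=\Phi_i(\mathbf x)$ for polynomials $\Phi_i\in\Q[a,b,b_1,b_2,u]$ which are independent of $p$. They have degree $O(i+1)$ and height $(i+2)^{O(1)}$. Define
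\[ \Psi=b^*-\sum_{i\geq0}\Phi_is^i , \]
and let $\Psi_m$ be its truncation to $i<m$. At the chosen prime above $q\in\mathcal B$, the point $\mathbf x$ and the Taylor series of $\phi$ are integral, and
\begin{equation}\label{eq:cong}
s\equiv0,\qquad\Psi_m(\mathbf x)\equiv0\pmod{s^m}\quad\text{for all }m .
\end{equation}

\subsection*{Subvarieties through $\mathbf x$}
Say that a variety has \textbf{complexity} at most $T$ if its ideal is generated by integer polynomials of degree and logarithmic height at most $T$. In a fixed number of variables, Gr\"obner bases, ideal quotients, representations of ideal members and prime components all admit polynomial bounds \cite{Sei,Dub}. The bounds for heights follow from those for degrees by Cramer's rule and the arithmetic B\'ezout theorem. We use this freely. The letter $c$ denotes absolute constants which may vary from line to line.

Let $Z\ni\mathbf x$ be a $\Q$-irreducible subvariety of the hypersurface defining $u$. Let it have dimension $r$ and complexity at most $T\geq2$.

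\begin{lemma}\label{lem:mult}
Suppose that $a$ is non-constant on $Z$ and that $T^c<p$. Then there is an integer $i_0\leq T^c$ such that $\Psi$ divides $s^{i_0}$ in the completed local ring of $Z$ at each generic point of $Z\cap\{s=0\}$.
\end{lemma}

\begin{proof}
The series $\Psi$ is analytic near $s=0$. There the equation $\Psi=0$ says that
\begin{equation}\label{eq:leaf}
\tau(b^*)=\gamma\,\tau(a^*),
\end{equation}
where $a^*=a+s$, and $\gamma$ is the M\"obius map determined by the $2$-jet $(a,b,b_1,b_2)$.

Suppose that \eqref{eq:leaf} holds on an analytic branch of $Z$. Analytic continuation multiplies the four periods by matrices $M_a,M_b,M_{a^*},M_{b^*}$, and replaces $\gamma$ by $M_b\gamma M_a^{-1}$. At a fixed general point of the branch we therefore have
\begin{equation}\label{eq:mono}
M_{b^*}\tau(b^*)=M_b\gamma M_a^{-1}M_{a^*}\tau(a^*)
\end{equation}
on the Zariski closure of the monodromy group. By Goursat's lemma and Deligne's theorem on the fixed part, the identity component of this closure is a product of copies of $\mathrm{PGL}_2$. There is one copy for each generic isogeny class among the non-constant members of the four elliptic families.

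The families given by $a$ and $b$ are not generically isogenous. Otherwise $Z$ would project to a modular curve of level at most $T^c<p$, and $E$ would have CM. Let the factor belonging to $a$ act through the stabiliser of $\tau(a)$, and let the other factors act trivially. Then $M_b=1$. Also $M_{a^*}$ fixes $\tau(a^*)$ and $M_{b^*}$ fixes $\tau(b^*)$, whether or not these families lie in the class of $a$. So \eqref{eq:mono} shows that the whole stabiliser of $\tau(a)$ fixes $\tau(a^*)$. Hence $s=0$ on $Z$, contrary to $s(\mathbf x)\neq0$.

Thus $\Psi$ vanishes on no branch. Cut $Z$ by $r-1$ general hyperplanes through a general point of a component of $Z\cap\{s=0\}$. On the resulting curve, $\Psi$ has at most an isolated zero there. Equation \eqref{eq:leaf} is a fixed polynomial relation between the coordinates and the values, at $a,b,a^*,b^*$, of solutions of Legendre's equation and their derivatives. These functions belong to a Noetherian chain of bounded order and degree. By Gabrielov and Khovanskii \cite{GK}, an isolated common zero of polynomials of degree at most $T$ in such a chain has multiplicity at most $T^c$. This bounds the length of the local ring modulo $\Psi$, and the lemma follows.
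\end{proof}

\begin{lemma}\label{lem:aux}
Keep the hypotheses of Lemma~\ref{lem:mult}, and let $R\geq2$. Then either $\beta\ll H/R+(TR)^c$, or $\mathbf x$ lies on a $\Q$-irreducible proper subvariety of $Z$ of complexity at most $(TR)^c$.
\end{lemma}

\begin{proof}
Let $A=\Q[Z]$. By Lemma~\ref{lem:mult}, the ideal quotient $(\Psi_{i_0+1},s^{i_0+1}):s^{i_0}$ of $A$ contains an element $\theta_0$ which vanishes on no component of $Z\cap\{s=0\}$. We may take it of degree and height at most $T^c$. Consequently there is $U\in A$, of similar size, such that formally
\[ U\Psi=s^{i_0}\theta,\qquad\theta=\sum_{i\geq0}\theta_is^i,\qquad\deg\theta_i\leq T^c(i+1). \]
The ring $A/(s,\theta_0)$ has dimension at most $r-2$, and is zero if $r=1$. So its elements of degree at most $n$ span a space of dimension at most $T^cn^{r-2}$.

Let $D\leq m$ be integers. We look for a non-zero $P\in A$ of degree at most $D$ which lies in $(\theta,s^m)$. We divide $P$ by $\theta$, one power of $s$ at a time. At stage $i$ we require the coefficient of $s^i$ in the remainder to lie in $(s,\theta_0)$. We write it linearly as $v\theta_0+v's$, subtract $s^iv\theta$, and move $v'$ to the next coefficient. By induction, the coefficient of $s^k$ always has degree at most $D+T^ck$.

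The $m$ stages thus impose at most $T^cm^{r-1}$ linear conditions on $P$, each of height at most $(Tm)^c$. The space of all $P$ has dimension at least $D^r/r!$. So there is a solution with $D\leq T^cm^{1-1/r}$. As $r\leq6$, we may choose $m\leq(TR)^c$ so that $D\leq m/R$. We obtain an identity
\[ s^{i_0}P=U_1\Psi_{m+i_0}+U_2s^{m+i_0}\quad\text{in }A, \]
in which $P$, $U_1$ and $U_2$ have height at most $(TR)^c$.

Discard the primes of $\mathcal B$ which divide a denominator in this identity; this lowers $\beta$ by at most $(TR)^c$. By \eqref{eq:cong}, $P(\mathbf x)$ has valuation at least $m$ at a prime above each remaining $q$. If $P(\mathbf x)\neq0$, the product formula gives $\beta\ll DH/m+(TR)^c$. Otherwise we take a component of $Z\cap\{P=0\}$ through $\mathbf x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
Take $R=p^{10\eta}$. Starting from the hypersurface defining $u$, apply Lemma~\ref{lem:aux} at most six times. All the complexities which occur are at most $R^c$, so the condition $T^c<p$ holds if $\eta$ is small.

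Either we obtain $\beta\ll H/R+R^c$, or we reach a variety on which $a$ is constant. In the latter case $h_j(x)\leq R^c$, so $H\ll R^c+\log p$. Then also $\beta\ll H+1$, because $s\neq0$. In both cases \eqref{eq:H} and Lemma~\ref{lem:basic}(2) give $\beta\lesssim p^{-10\eta}h(x)+p^{1/4}$ for small $\eta$. Together with \eqref{eq:M}, this proves the proposition.
\end{proof}

From now on $\eta$ is fixed as in Proposition~\ref{prop:disc}.

\section{Points of small conductor}\label{sec:GRH}

We use two consequences of GRH, both for a number field $k$ of bounded degree. Let $\mathcal S$ be a set of rational primes which contains $2$ and the primes ramified in $k$, with $\sum_{q\in\mathcal S}\log q\ll\cN\leq p$.
\begin{enumerate}
\item[(A)] If $Y\geq p^\eta\cN^2$, then $\gg Y/\log Y$ primes $q\leq Y$ outside $\mathcal S$ have a factor of degree one in $k$.
\item[(B)] Consider two $2$-adic representations of $G_k$ of bounded dimension, unramified outside $\mathcal S$. If their characters differ, then they differ at the Frobenius of a prime of degree one outside $\mathcal S$, of norm $\lesssim\cN^2$.
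\end{enumerate}
Both follow from the effective Chebotarev theorem \cite[\S2]{Ser}. For (B) one uses the Faltings--Serre argument. The difference of the characters is a linear form on the $\Z_2$-algebra generated by the two representations. Make this form primitive, and apply Chebotarev to the image of $G_k$ in the reduction of the algebra modulo $2$, which is a group of bounded order.

\begin{proposition}\label{prop:GRH}
Assume GRH, and let $p$ be large. If $h(x)\leq p^2$ and $\cN\leq p^{1-\eta}$, then $x^\sigma\in w\Gamma_n(x)$ for some $n$ with $pn\lesssim\cN^2$.
\end{proposition}

\begin{proof}
Put $\rho=\lambda^2/\chi_p$, where $\chi_p$ is the cyclotomic character, and let $r$ be the adjoint of the $2$-adic representation of $E$. Both are unramified outside $2pM$. At a prime $\fq\nmid2pM$, the Frobenius trace $a_\fq$ of a good twist of $E$ satisfies
\begin{equation}\label{eq:aq}
a_\fq^2\equiv N\fq\,\big(\rho(\fq)+2+\rho(\fq)^{-1}\big)\pmod p .
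\end{equation}
Theorem~\ref{thm:BD} shows that $(\rho\rho^\sigma)^6=1$.

\emph{Step 1: $E$ is geometrically isogenous to $E^\sigma$.} Let $k/K$ be the field cut out by $\rho\rho^\sigma$. Suppose that $\fq$ lies below a degree one prime of $k$, of norm $q<p^2/16$. Then \eqref{eq:aq} gives $a_\fq\equiv\pm a_{\sigma\fq}\pmod p$, and so $a_\fq=\pm a_{\sigma\fq}$ by the Hasse bound. By (B), $r$ and $r^\sigma$ have the same character on $G_k$. The claim follows from Faltings' isogeny theorem.

\emph{Step 2: the degree.} Let $\varphi:E\to E^\sigma$ be a cyclic isogeny, of degree $N$. We claim that $N\lesssim\cN^2$. By Masser and W\"ustholz \cite{MW} we have $\log N\ll\log p$, so we may put the prime factors of $N$ into $\mathcal S$.

Consider the function on $G_\Q$ which is $0$ on $G_K$ and is $4(\tr r(\gamma^2)-3)$ for $\gamma\notin G_K$. It is a virtual character of bounded dimension, obtained from the induction of $r$ by the second Adams operation. Suppose that it vanished. Frobenius elements are semisimple and dense, so we would have $r(\gamma^2)=1$ for all $\gamma\notin G_K$. Conjugation by $\gamma$ would then invert the image of $r$, making it abelian. This is impossible, as $E$ has no CM.

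By (B), there is thus a prime $q\lesssim\cN^2$ outside $\mathcal S$, inert in $K$, for which the Frobenius $\pi$ of the reduction over $\F_{q^2}$ is not an integer. Composing the reduction of $\varphi$ with the $q$-power Frobenius gives an endomorphism $\alpha$ of degree $Nq$. A conjugate of $\varphi$ is $\pm\hat\varphi$, so $\alpha^2=\pm N\pi$. Hence
\[ \tr(\alpha)\,\alpha=N(q\pm\pi)\neq0 . \]
The kernel of $\alpha$ on $E[N]$ is cyclic, so $N\mid\tr\alpha$. As $(\tr\alpha)^2\leq4Nq$, we get $N\leq4q$, proving the claim.

The same argument applies to $E/C$, and bounds the degree $N'$ of the cyclic isogeny from $E/C$ to its conjugate. In particular $N,N'<p^2$.

\emph{Step 3: the subgroups.} Suppose that $p\nmid N$. Then $\varphi(C)=C^\sigma$, for otherwise $N'=p^2N$. So $\rho=\rho^\sigma$, and $\rho^{12}=1$. Apply (A) to the field cut out by $\rho$, with $Y=p^{2-\eta}$. By \eqref{eq:aq}, we find $\gg Y/\log Y$ primes $q\leq Y$ with $4q\equiv a^2\pmod p$ for some $|a|\leq2\sqrt Y$. But only $O(Y^{3/2}/p)=O(Yp^{-\eta/2})$ integers up to $Y$ have this property, a contradiction.

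Therefore $N=pn$ with $p\nmid n$. If $C\not\subset\ker\varphi$, then also $C^\sigma\not\subset\ker\hat\varphi$, and again $N'=p^2N$. So $C\subset\ker\varphi$ and $C^\sigma\subset\ker\hat\varphi$, which means that $x^\sigma\in w\Gamma_n(x)$.
\end{proof}

\section{Assembling the proof}\label{sec:end}

We assume GRH, and write $h=h(x)$.

\begin{lemma}\label{lem:large}
The point $x$ is large. Moreover, $\ip x{T_mx^\sigma}\geq-o(h)$ for each fixed $m$.
\end{lemma}

\begin{proof}
Suppose first that $h\geq p^{1+3\eta}$. By \eqref{eq:trace}, we have $-\tr(T_m\Gamma)\lesssim\sqrt p\,\delta_\Gamma$ for all $\Gamma\in\cH$. So Proposition~\ref{prop:vojta}(b) applies to $e=-T_m$ and $y=x^\sigma$.

Otherwise, Proposition~\ref{prop:disc} gives $\cN\leq p^{1-\eta}$. By Propositions~\ref{prop:GRH} and~\ref{prop:disc}, we have $x^\sigma\in w\Gamma_n(x)$ with
\[ \sqrt{pn}\lesssim p^{-10\eta}h . \]
Thus $x$ is large, and $n\lesssim p^{1-14\eta}$. The divisor $T_m(x^\sigma)$ is part of $T_mw\Gamma_n(x)$, and the latter does not contain $x$. Mumford's inequality, applied to the remaining points, gives
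\[ \ip x{T_mx^\sigma}\geq\ip x{T_mw\Gamma_nx}-\tO(nh/p). \]
Now $T_mw\Gamma_n$ is a sum of boundedly many $w\Gamma_k$ with $k\leq mn$. By \eqref{eq:trace} and Lemmas~\ref{lem:basic}(3) and~\ref{lem:short}(4), each of them satisfies
\[ \ip x{w\Gamma_kx}=\tO\big(h\sqrt{n/p}+(pn)^{1/4}\sqrt h+n\big)=o(h).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) We use the quotient of analytic rank zero, as in the work of Mazur and Merel. Put $y=wx^\sigma$, and suppose that $y\neq x$. Let $\mathcal L\in\T$ have coordinates $L(f,1)$. The vector $x+x^\sigma$ is rational, so Theorem~\ref{thm:rank} shows that $x_f=y_f$ whenever $L(f,1)\neq0$. Hence
\begin{equation}\label{eq:LL}
\ip x{\mathcal Lx}=\ip x{\mathcal Ly}.
\end{equation}
For any $t>0$, the functional equation gives
\[ \mathcal L=\sum_{m\geq1}\frac{T_m}m\Big(\exp(-2\pi mt)-w\exp\big(-2\pi m/(pt)\big)\Big). \]
For the values of $t$ used below, the terms with $p\mid m$ or $m>p^2$ contribute an element of supremum norm $o(1)$, and we omit them.

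First take $t=p^{-1/2}$. Up to a negligible tail, $\mathcal L$ is then a combination of elements of $\cH$ with $\ell\lesssim\sqrt p$ and $Q\lesssim1$, so it is tame. By \eqref{eq:trace}, $\tr\mathcal L=(\zeta(2)+o(1))g$. Proposition~\ref{prop:equi} gives
\[ \ip x{\mathcal Lx}=(\zeta(2)+o(1))h . \]

Next take $t=A/p$, where $A$ is a large constant. The point $x$ is non-CM and differs from $y$. So there is an integer $n\geq2$ such that $x$ occurs in $T_m(y)$ only if $m=nk^2$, and then at most once. By Mumford's inequality, the terms without $w$ contribute to $\ip x{\mathcal Ly}$ at most
\[ \tfrac12\zeta(2)h+O\Big(\frac hp\sum_m\frac{\deg T_m}m\exp(-2\pi mA/p)\Big)=\big(\tfrac12\zeta(2)+O(1/A)\big)h . \]
The terms with $w$ contribute $-\sum_mm^{-1}\exp(-2\pi m/A)\ip x{T_mx^\sigma}$. Those with $m>A^2$ give $O(h/A)$, since $\|T_m\|_\infty\leq\deg T_m$. The others give at most $o(h)$, by Lemma~\ref{lem:large}. For large $A$ and $p$ this contradicts \eqref{eq:LL}. Hence $x^\sigma=wx$.

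(2) By (1) and Lemma~\ref{lem:large}, every point under consideration is large and maps to $X_0^+(p)(\Q)$. By Proposition~\ref{prop:three}, there are at most two isogeny classes.

For $\gamma\in G_\Q$, consider the parity of the exponent of $p$ in the degree of an isogeny $E\to E^\gamma$. As $E$ has no CM, this parity depends only on $\gamma$ and on the isogeny class of $E$. By (1), it is even exactly when $\gamma\in G_K$. So the isogeny class determines $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Only finitely many CM $j$-invariants have degree at most $2$. Let $E/K$ have CM by an order in a field $L$, and let $p$ be large. Then $G_{KL}$ acts on $E[p]$ through a subgroup of bounded index in a Cartan subgroup. If $K\neq L$, then $G_K$ also meets the other coset of the normaliser, so $E[p]$ is irreducible. If $K=L$, then $K$ has class number one. The first assertion now follows from Theorem~\ref{thm:main}. In particular, a prime $p>p_0$ is an isogeny prime for at most eleven quadratic fields.

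For $131<p\leq p_0$ with $p\neq163$, the curve $X_0(p)$ has no non-cuspidal rational point \cite{Maz}, and only finitely many quadratic points \cite{Bars}. This gives the constant $B$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Abr} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, IMRN (1996).
\bibitem{Ban} B. S. Banwait, \emph{Explicit isogenies of prime degree over quadratic fields}, arXiv:2101.02673.
\bibitem{BD1} B. S. Banwait and M. Derickx, \emph{Explicit isogenies of prime degree over number fields}, arXiv:2203.06009.
\bibitem{BD2} B. S. Banwait and M. Derickx, \emph{Towards strong uniformity for isogenies of prime degree}, arXiv:2302.08350.
\bibitem{BNP} B. S. Banwait, F. Najman and O. Padurariu, \emph{Cyclic isogenies of elliptic curves over fixed quadratic fields}, arXiv:2206.08891.
\bibitem{BT} M. Barcau and G. C. \c{T}urca\c{s}, \emph{Quadratic fields and new points on curves}, arXiv:2612.34903.
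\bibitem{Bars} F. Bars, \emph{Bielliptic modular curves}, J. Number Theory 76 (1999).
\bibitem{Bru} A. Brumer, \emph{The rank of $J_0(N)$}, Ast\'erisque 228 (1995).
\bibitem{CU} L. Clozel and E. Ullmo, \emph{Correspondances modulaires et mesures invariantes}, J. reine angew. Math. 558 (2003).
\bibitem{DLF} N. Dogra and S. Le Fourn, \emph{Quadratic Chabauty for modular curves and modular forms of rank one}, arXiv:1906.08751.
\bibitem{Dub} T. Dub\'e, \emph{The structure of polynomial ideals and Gr\"obner bases}, SIAM J. Comput. 19 (1990).
\bibitem{GK} A. Gabrielov and A. Khovanskii, \emph{Multiplicity of a Noetherian intersection}, Amer. Math. Soc. Transl. Ser. 2, 186 (1998).
\bibitem{Gal} S. Galbraith, \emph{Rational points on $X_0^+(p)$}, Experiment. Math. 8 (1999).
\bibitem{GS} H. Gillet and C. Soul\'e, \emph{On the number of lattice points in convex symmetric bodies and their duals}, Israel J. Math. 74 (1991).
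\bibitem{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).
\bibitem{KL} V. Kolyvagin and D. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).
\bibitem{KM} E. Kowalski and P. Michel, \emph{A lower bound for the rank of $J_0(q)$}, Acta Arith. 94 (2000).
\bibitem{LV} E. Larson and D. Vaintrob, \emph{Determinants of subquotients of Galois representations associated with abelian varieties}, J. Inst. Math. Jussieu 13 (2014).
\bibitem{MW} D. Masser and G. W\"ustholz, \emph{Estimating isogenies on elliptic curves}, Invent. Math. 100 (1990).
\bibitem{Maz} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).
\bibitem{MU} P. Michel and E. Ullmo, \emph{Points de petite hauteur sur les courbes modulaires $X_0(N)$}, Invent. Math. 131 (1998).
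\bibitem{Mom} F. Momose, \emph{Isogenies of prime degree over number fields}, Compositio Math. 97 (1995).
\bibitem{Mum} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. 87 (1965).
\bibitem{Par} P. Parent, \emph{Heights on squares of modular curves}, with an appendix by P. Autissier, arXiv:1606.09553.
\bibitem{Paz} F. Pazuki, \emph{Modular invariants and isogenies}, Int. J. Number Theory 15 (2019).
\bibitem{Pol} A. Polyanskii, \emph{On almost-equidistant sets II}, arXiv:1708.02039.
\bibitem{Rib} K. Ribet, \emph{Endomorphisms of semi-stable abelian varieties over number fields}, Ann. of Math. 101 (1975).
\bibitem{Sei} A. Seidenberg, \emph{Constructions in algebra}, Trans. Amer. Math. Soc. 197 (1974).
\bibitem{Ser} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981).
\bibitem{Voj} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).
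\bibitem{Yap} J. W. Yap, \emph{A new proof of Merel's uniform boundedness theorem}, arXiv:2611.39721.
\bibitem{Yu1} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).
\bibitem{Yu2} X. Yuan, \emph{On volumes of arithmetic line bundles}, Compos. Math. 145 (2009).
\bibitem{YZ} X. Yuan and S. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).
\bibitem{Zh1} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).
\bibitem{Zh2} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).
\end{thebibliography}

\end{document}
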